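# Real simple modules and open orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple module over a symmetric quiver Hecke algebra has a simple square if and only if its component of Lusztig's nilpotent variety has an open orbit. In that case the corresponding dual canonical and dual semicanonical vectors coincide. This proves the open orbit conjecture of Geiss, Leclerc and Schröer in all symmetric types. It also proves the Lapid–Mínguez conjecture classifying the square-irreducible representations of p-adic $GL_n$. We further determine which irreducible finite-dimensional $Y(\mathfrak{gl}_n)$-modules have irreducible tensor square.

## 1. Introduction

Khoroshkin and Nazarov [KN] study intertwining operators between tensor products of the $Y(\mathfrak{gl}_n)$-modules $A^\ell_z=\bigwedge^\ell\mathbb C^n$. They take the parameters $z$ in general position, where these products are irreducible. At special parameters, the subquotients give all irreducible finite-dimensional modules up to twist. The basic problem is then to understand products of these subquotients and their intertwiners.

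The same problem arises for affine Hecke algebras, p-adic $GL_n$ and quiver Hecke algebras. Products behave well when one factor is *real*, meaning that its square is simple [KKKO1]. Leclerc [Le] showed that not every simple module is real. We determine which ones are.

Fix a symmetric Kac–Moody algebra, with preprojective algebra $\Pi$. Each irreducible component $Z$ of a variety of nilpotent $\Pi$-modules labels a simple quiver Hecke module $L_Z$, a dual canonical vector $b_Z=[L_Z]$ (at $q=1$), and a dual semicanonical vector $\rho_Z$. Call $Z$ *rigid* if it contains an open orbit. There are two conjectures.

* **Open orbit conjecture** [GLS1, Conj. 18.1]. If $Z$ is rigid, then $b_Z=\rho_Z$.
* **Reality conjecture.** $L_Z$ is real if and only if $Z$ is rigid. The "if" part goes back to Geiss and Schröer [GS, Conj. 5.3]. The equivalence in type A is due to Lapid and Mínguez [LM1], [LM3, Conj. 3.4.C].

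### Previous results

Cluster monomials are real and lie in both bases [GLS1, KKKO2, Qi]. In type A, Lapid and Mínguez proved the reality conjecture for regular multisegments [LM1], and recently for multiplicity-free ones [LM4].

Droschl [Dr] has just proved, using vanishing cycles, that rigid implies real in type A. He also computes socles and pole orders when one factor is rigid. Sakamoto [Sa] proved that real modules are cluster monomials in categories of acyclic cluster type. The implication from real to rigid remained open in general, already in type A.

### New results

**Theorem A.** *In every symmetric Kac–Moody type, $L_Z$ is real if and only if $Z$ is rigid. In that case $b_Z=\rho_Z$.*

Write $\hom(Z,Z')$ and $\operatorname{ext}^1(Z,Z')$ for the generic dimensions. Let $Z'*Z$ be the component whose general point is an extension $0\to x\to u\to y\to0$ with $x\in Z$ and $y\in Z'$ general [AL, Thm. 3.1]. Let $\Lambda(L,L')$ be the degree of the renormalized R-matrix $L\circ L'\to L'\circ L$.

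**Theorem B.** *Let $Z,Z'$ have dimension vectors $\nu,\nu'$, and suppose $L_Z$ is real. Then*
$$\Lambda(L_Z,L_{Z'})=2\hom(Z,Z')-(\nu,\nu'),\qquad \Lambda(L_{Z'},L_Z)=2\hom(Z',Z)-(\nu,\nu').$$
*The head of $L_Z\circ L_{Z'}$ is $L_{Z'*Z}$, up to grading shift. The product is simple if and only if $\operatorname{ext}^1(Z,Z')=0$.*

In type A, Theorem B also follows from Theorem A together with [Dr]. Our proofs do not use [Dr].

The irreducible representations $\pi(Z)$ of p-adic general linear groups on a cuspidal line multiply, under parabolic induction, as the dual canonical basis of type A; see [LNT] and [LM3, §3]. We therefore obtain the conjecture of [LM1] and the irreducibility criterion conjectured in [LM2].

**Corollary C.** *The representation $\pi(Z)\times\pi(Z)$ is irreducible if and only if $Z$ is rigid. In that case $\pi(Z)\times\pi(Z')$ is irreducible if and only if $\operatorname{ext}^1(Z,Z')=0$.*

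For Yangians the answer depends on $n$. Let $\mathfrak m$ be a finite multiset of integer segments $[p,q]$, each with at most $n$ elements. Let $V(\mathfrak m)$ be the irreducible subquotient of $\bigotimes_{[p,q]\in\mathfrak m}A_p^{q-p+1}$ containing the product of the highest vectors.

Let $W$ be a graded vector space with an operator $A$ of degree $-1$ having one Jordan block in degrees $p,\dots,q$ for each $[p,q]\in\mathfrak m$. Let $\mathcal E_j$ be the space of degree $j$ endomorphisms of $W$ commuting with $A$, modulo those factoring through a free $\mathbb C[A]/(A^n)$-module.

**Theorem D.** *The $Y(\mathfrak{gl}_n)$-module $V(\mathfrak m)\otimes V(\mathfrak m)$ is irreducible if and only if $[B,\mathcal E_0]=\mathcal E_1$ for some $B\in\mathcal E_1$.*

Up to twist, every irreducible finite-dimensional module is a tensor product of shifts of the $V(\mathfrak m)$, with shifts distinct modulo $\mathbb Z$. It is real exactly when all these factors are, so Theorem D covers every case. Section 8 also gives the characters of the real modules.

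### Method

The dimension types of the flags in a $\Pi$-module span a polytope. The key result, Theorem 4.1, says that a component is determined by the vertex of its polytope in any one prescribed direction. It follows that $b_Z$ and $\rho_Z$ have the same Newton polytope. We then show that reality and rigidity are both equivalent to one strict inequality on this polytope.

Several ideas have precedents.

* Flags are related to submodules over an auxiliary algebra in [GLS2].
* Chern classes are used to detect subrepresentations in [CB2].
* Equality of Newton polytopes of cluster bases was conjectured by Fei [Fe]. The theta-function analogue of Theorem 4.2(1) is in [CMMM], and [Ba] has related results for MV polytopes.
* Sakamoto [Sa] combines Newton polytopes with a tropical bound on R-matrices in the acyclic case.

We do not address whether every rigid module is reachable by mutations, nor products of two non-real modules.

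## 2. Notation and quoted results

We work over $\mathbb C$ and write $\hom$ for $\dim\operatorname{Hom}$. Fix a finite graph without loops, with vertex set $I$ and $m_{ij}$ edges between $i$ and $j$. Put $(\alpha_i,\alpha_j)=2\delta_{ij}-m_{ij}$. Adding a vertex if necessary, assume $|I|\ge2$.

An arrow $h$ of the double quiver has source $s(h)$, target $t(h)$, reverse $\bar h$ and sign $\varepsilon(h)=-\varepsilon(\bar h)$. The algebra $\Pi$ is defined by $\sum\varepsilon(h)\bar hh=0$. All $\Pi$-modules $x,y,u$ below are finite-dimensional and nilpotent. Let $\mathcal N(V)$ be the variety of such module structures on an $I$-graded space $V$.

A *word* is a sequence $\mathbf i=(i_1,\dots,i_r)$ in $I$ with $i_k\ne i_{k+1}$. Fix one. A *flag* in $x$ is a chain of submodules
$$0=x_0\subset x_1\subset\dots\subset x_r=x$$
with $x_k/x_{k-1}$ supported at $i_k$. Its *type* is $a=(\dim x_k/x_{k-1})_k\in\mathbb N^r$. Let $F(x)$ be the set of types of flags in $x$, and let $\operatorname{Pol}(x)$ be its convex hull. Both may be empty.

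The condition $a\in F(x)$ is closed in $x$. So these sets have generic values $F(Z)$ and $\operatorname{Pol}(Z)$ on a component $Z$. Let $Z^\circ$ be the set of $x\in Z$ that lie on no other component and satisfy $F(x)=F(Z)$. It is invariant, dense in $Z$, and open in $\mathcal N(V)$.

For $f$ in the graded dual of $U(\mathfrak n)$, put
$$\Psi(f)=\sum_{a\in\mathbb N^r}f\big(e_{i_1}^{(a_1)}\cdots e_{i_r}^{(a_r)}\big)\,t^a .$$
The map $\Psi$ is a ring homomorphism. Let $\operatorname{Newt}(f)$ be the Newton polytope of $\Psi(f)$.

Call $\mathbf i$ *long* if $\mathbf i=\mathbf j\mathbf j$, where $\mathbf j$ consists of $d$ copies of an enumeration of $I$ and $d$ bounds the heights of all weights under consideration. In those weights $\Psi$ is injective, and every module has a flag for $\mathbf j$.

We use the following known facts. Flags are read from the bottom throughout. The opposite convention replaces each component by its dual.

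**(F1)** [Lu2] The $\rho_Z$ form a basis. For general $x\in Z$, the coefficient of $t^a$ in $\Psi(\rho_Z)$ is the Euler characteristic of the variety of flags of type $a$ in $x$.

**(F2)** [KL, Ro, VV] Let $R(\nu)$ be the quiver Hecke algebra of the graph, with $Q_{ij}(u,v)=\pm(u-v)^{m_{ij}}$ for $i\ne j$. Let $1_a$ be the idempotent of the sequence $i_1^{a_1}\cdots i_r^{a_r}$. Then $[L\circ L']=[L][L']$, and the coefficient of $t^a$ in $\Psi([L])$ is the integer $\dim 1_aL/\prod a_k!$. The classes $b_Z$ of the graded simple modules form the dual canonical basis. This is a $\mathbb Z$-basis of the dual of the divided power form of $U(\mathfrak n)$.

**(F3)** If $1_aL_Z\ne0$, then $a\in F(Z)$.

Indeed, the simple perverse sheaf labelled by $Z$ is then a shifted summand of Lusztig's flag complex of type $a$. Its singular support contains $Z$ [KS, Thm. 6.2.2]. Every point in the singular support of that complex has a flag of type $a$ [Lu1, §13].

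**(F4)** [CB3, Lemma 1] For modules with dimension vectors $\nu,\nu'$,
$$\dim\operatorname{Ext}^1(x,y)=\hom(x,y)+\hom(y,x)-(\nu,\nu').$$
The variety $\mathcal N(V)$ has pure dimension $\dim GL(V)-(\nu,\nu)/2$ [Lu1, §12]. Hence the orbit of $x$ is open exactly when $\operatorname{Ext}^1(x,x)=0$, that is, when $\hom(x,x)=(\nu,\nu)/2$.

Facts about R-matrices are recalled in Sections 6 and 7.

## 3. Flags and a three-term complex

For $a,c\in\mathbb Z^r$, put $\operatorname{wt}a=\sum a_k\alpha_{i_k}$ and $|a|=\sum_k(a_1+\dots+a_k)$. Define
$$\kappa_0(a,c)=\sum_{k\ge l}\delta_{i_ki_l}a_kc_l,\qquad \kappa_1(a,c)=\sum_{k>l}m_{i_ki_l}a_kc_l,\qquad \kappa_2(a,c)=\sum_{k>l}\delta_{i_ki_l}a_kc_l,$$
and $\kappa=\kappa_0-\kappa_1+\kappa_2$. Directly from the definitions,
$$\kappa(a,c)+\kappa(c,a)=(\operatorname{wt}a,\operatorname{wt}c),\tag{1}$$
$$\kappa_1(w,a)=-\kappa_1(a,w)\quad\text{and}\quad\kappa_2(w,a)=-\kappa_0(a,w)\qquad\text{if }\operatorname{wt}w=0.\tag{2}$$

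### The lattice of flags

Flags in $x$ are closed under termwise sum and intersection. Writing $[M]$ for the type of a flag $M$, we have
$$[M+M']+[M\cap M']=[M]+[M'].$$
So the flags maximizing a linear function of the type form a sublattice. In particular, *each vertex of $\operatorname{Pol}(x)$ is the type of exactly one flag*. By (F1), $\operatorname{Newt}(\rho_Z)=\operatorname{Pol}(Z)$, and the vertex coefficients are $1$.

If $x$ has a flag, it has a largest flag $M^+$ and a smallest flag $M^-$. Denote their types by $a^\pm(x)$. They are the unique maximizer and minimizer of $|\cdot|$ on $\operatorname{Pol}(x)$.

In $M^+$, the layer $x_k/x_{k-1}$ is the largest submodule of $x/x_{k-1}$ supported at $i_k$. The flag $M^-$ has the dual description. Thus homomorphisms map largest flags into largest flags, and surjections map smallest flags onto smallest flags.

### Rees modules

Grade $\Pi[z]$ by $\deg z=1$ and $\deg h=-1$. For a graded module $N$, write $N_{k,i}$ for its part of degree $k$ at vertex $i$. Let $\mathcal A$ be the abelian category of graded modules with finite-dimensional pieces such that

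* $N_k=0$ for $k\le0$;
* $z:N_{k-1,i}\to N_{k,i}$ is bijective unless $1\le k\le r$ and $i=i_k$.

The type $[N]=(\dim N_k-\dim N_{k-1})_k$ is additive, and $|[N]|>0$ for $N\ne0$.

Let $\mathcal J\subset\mathcal A$ consist of the objects with $N_r=0$. Their types have weight zero. The category $\mathcal J$ is the module category of a finite-dimensional algebra $J$. Indeed, an object is determined by the spaces $N_{k,i_k}$ and the maps between them induced by $z$ and by the arrows. The former maps increase $k$ and the latter decrease it. Since $z$ is central, each path equals a decreasing path followed by an increasing one, and there are finitely many of those.

We identify a flag with its Rees module $M=\bigoplus_kx_k\in\mathcal A$, where $x_k=x$ for $k\ge r$. If $[M]=a$, then $M$ is free over $\mathbb C[z]$, with $a_k$ generators in degree $k$ at vertex $i_k$. The flags contained in $M$ are the subobjects whose quotient lies in $\mathcal J$. All flags in $x$ correspond to subobjects of $M^+/M^-\in\mathcal J$.

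For a flag $M$ and $N\in\mathcal A$, define a complex $K(M,N)$ in degrees $0,1,2$:
$$\bigoplus_i\operatorname{Hom}_z(M_{\bullet,i},N_{\bullet,i})_0\xrightarrow{d^0}\bigoplus_h\operatorname{Hom}_z(M_{\bullet,s(h)},N_{\bullet,t(h)})_{-1}\xrightarrow{d^1}\bigoplus_i\operatorname{Hom}_z(M_{\bullet,i},N_{\bullet,i})_{-2}.$$
Here $\operatorname{Hom}_z(\ ,\ )_j$ denotes $\mathbb C[z]$-linear maps of degree $j$, and
$$d^0\varphi=(h\varphi-\varphi h)_h,\qquad d^1\xi=\sum_h\varepsilon(h)(\bar h\xi_h+\xi_{\bar h}h).$$
This is a filtered version of the complex in [CB3]. Its terms are exact in $N$ and depend only on the underlying $\mathbb C[z]$-modules.

**Lemma 3.1.** *Let $M$ be a flag in $x$, and put $Q=M[z^{-1}]/M$.*

1. *$\dim K^j(M,N)=\kappa_j([M],[N])$, and $H^0K(M,N)=\operatorname{Hom}(M,N)$.*
2. *$K^2(M,N)^*$ is the space of $I$-graded $\mathbb C[z]$-linear maps $\varphi:N\to Q$ of degree $0$. Such a map annihilates $\operatorname{im}d^1$ if and only if it is $\Pi[z]$-linear.*
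3. *$H^2K(M,N)^*=\operatorname{Hom}(N,M^+/M)$.*

*Proof.* Part (1) follows by evaluating on free generators. For $K^2$ one uses $N_{k-2,i_k}\cong N_{k-1,i_k}$, which holds because $i_{k-1}\ne i_k$.

For (2), pair $\xi:M\to N$ of degree $-j$ with $\varphi:N\to Q$ of degree $j-2$ by taking the coefficient of $z^{-2}$ in $\operatorname{tr}(\varphi\xi)\in\mathbb C[z^{\pm1}]/\mathbb C[z]$.

A generator of $M$ in degree $k$ gives a summand of $Q$ with socle in degree $k-1$. Maps of degree $0$ from $N$ to this summand are functionals on $N_{k-1}$, and maps of degree $-1$ are functionals on $N_k$. We have $N_{k-2,i_k}\cong N_{k-1,i_k}$, and $N_{k-1,i}\cong N_{k,i}$ for $i\ne i_k$. So the pairing is perfect for both $K^2$ and $K^1$. Cyclicity of the trace gives
$$\langle d^1\xi,\varphi\rangle=\sum_h\varepsilon(h)\langle\xi_h,\varphi\bar h-\bar h\varphi\rangle,$$
which proves (2).

The image of a $\Pi[z]$-linear map $N\to Q$ belongs to $\mathcal J$. It therefore has the form $M'/M$ for a flag $M'$, and lies in $M^+/M$. This proves (3). ∎

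Fix an $I$-graded space $V$ and a chain of graded subspaces of type $a$, with Rees module $M$. Let $\mathcal N_a\subset\mathcal N(V)$ be the set of structures $u$ for which this chain is a flag, denoted $M_u$.

The preprojective relation defines $\mathcal N_a$ as the zero locus of a quadratic map $K^1(M,M)\to K^2(M,M)$, whose differential at $u$ is $d^1$. Therefore
$$\text{every component of }\mathcal N_a\text{ has dimension at least }(\kappa_1-\kappa_2)(a,a).\tag{3}$$

**Lemma 3.2.** *A component $Z$ with $F(Z)\ne\emptyset$ is determined by $a^+(Z)$.*

*Proof.* This is the usual string parametrization. The locus in $\mathcal N_a$ where $M_u$ is the largest flag is irreducible or empty, by induction on $r$.

To see this, note that $u'=u/u_1$ ranges over the open subset of the corresponding locus for $(i_2,\dots,i_r)$ where $u'_{i_1}\to\bigoplus_{s(h)=i_1}u'_{t(h)}$ is injective. Here the subscripts on $u'$ denote vertices. The extensions $u$ of $u'$ are the linear maps from the cokernel to $\mathbb C^{a_1}$, so they form a vector bundle.

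If $a^+(Z)=a^+(Z')=a$, then $Z^\circ$ and $Z'^\circ$ cut out nonempty open subsets of this locus. These subsets meet, so $Z=Z'$. ∎

## 4. A vertex determines the component

**Theorem 4.1.** *Let $\theta$ be a rational linear form on $\mathbb R^r$. Suppose the same point $a$ is the unique maximizer of $\theta$ on $\operatorname{Pol}(Z)$ and on $\operatorname{Pol}(Z')$. Then $Z=Z'$.*

*Proof.* Use descending induction on $|a|$, for fixed weight. If $a=a^+(Z)=a^+(Z')$, apply Lemma 3.2.

Otherwise, let $s>0$ be the least number for which $a$ is not the unique maximizer of
$$\vartheta=\theta+s|\cdot|$$
on $F(Z)\cup F(Z')$. The number $s$ is rational, and $a$ is still a maximizer. We apply linear forms to objects of $\mathcal A$ through their types.

Put $U=Z^\circ\cap\mathcal N_a$ and $U'=Z'^\circ\cap\mathcal N_a$. These are nonempty open subsets of $\mathcal N_a$. For $u\in U\cup U'$, maximality of $M_u$ for $\theta$ gives
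$$\vartheta>0\text{ on every nonzero quotient of }M_u\text{ lying in }\mathcal J.\tag{4}$$

Let $M'_u\supset M_u$ be the largest flag maximizing $\vartheta$. Its type is the maximizer of $\vartheta$ in $F(u)$ with the largest value of $|\cdot|$. So this type is constant on $U$, say $a+w$, and constant on $U'$, say $a+w'$.

**Claim.** $a+w\in F(Z')$.

Granting the claim, a flag of type $a+w$ in $y\in U'$ is contained in $M'_y$, so $|w|\le|w'|$. By symmetry equality holds, and then $w=w'$. This vector is nonzero by the choice of $s$. For small $\epsilon>0$, the point $a+w$ is the unique maximizer of $\vartheta+\epsilon|\cdot|$ on both polytopes, and induction applies.

To prove the claim we may assume $w\ne0$. Note that $\vartheta(w)=0$.

*Step 1: a projective variety.* Consider pairs $(N,\varphi)$, with $N\in\mathcal J$ of type $w$ and $\varphi\in K^2(M,N)^*$, such that
$$\vartheta(N')\le0\text{ for all }N'\subset N,\quad\text{strictly if }N'\ne0\text{ and }\varphi(N')=0.\tag{5}$$
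The datum $\varphi$ is a tuple of functionals on the spaces $N_{k-1,i_k}$. So a pair is a module over a one-point coextension of $J$, of dimension $1$ at the new vertex.

Give a submodule with $J$-part $N'$ and dimension $d\in\{0,1\}$ at the new vertex the weight
$$\vartheta(N')+\epsilon\big(|[N']|-d|w|\big),$$
where $\epsilon>0$ is small. Condition (5) says that all proper nonzero submodules have negative weight. Weight zero cannot occur for such submodules, so semistability and stability agree.

The coextension algebra is finite-dimensional and the dimension vector is indivisible. By King [Ki, Props. 4.3 and 5.3], these pairs have a projective fine moduli space $\mathcal S$. Let $(\mathbf N,\boldsymbol\varphi)$ be the universal pair, normalized so that the line bundle at the new vertex is trivial. Neither $\mathcal S$ nor the vector bundles $K^j(M,\mathbf N)$ depend on $u$.

*Step 2: bundles and sections.* Let $u\in U\cup U'$. By (4) and (5), $\operatorname{Hom}(M_u,N)=0$ at every point of $\mathcal S$. So $d^0_u$ is injective on each fibre, and
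$$\mathcal V_u=(\operatorname{coker}d^0_u)^*$$
is a vector bundle on $\mathcal S$ of rank $\ell=(\kappa_1-\kappa_0)(a,w)$. *Its Chern classes do not depend on $u$.* Since $d^1_ud^0_u=0$, it has the section $\sigma_u=\boldsymbol\varphi\circ d^1_u$.

By Lemma 3.1, $\sigma_u$ vanishes at $(N,\varphi)$ exactly when $\varphi$ is a morphism $N\to M^+_u/M_u$. The image of such a morphism has $\vartheta\le0$, because $M_u$ maximizes $\vartheta$. Its kernel thus has $\vartheta\ge0$, and is zero by (5). Conversely, a flag of type $a+w$ containing $M_u$ gives a pair satisfying (5). Hence

> the zeros of $\sigma_u$ are in bijection with the flags of type $a+w$ in $u$ that contain $M_u$.

For $u\in U$ there is exactly one such flag, namely $M'_u$.

*Step 3: a dimension estimate.* Let $\mathcal Z\subset U\times\mathcal S$ be the set of pairs $(u,p)$ with $\sigma_u(p)=0$. It maps bijectively to $U$. By (3), it has an irreducible component $\mathcal Z_0$ of dimension at least $(\kappa_1-\kappa_2)(a,a)$.

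Consider the fibre of $\mathcal Z\to\mathcal S$ over $(N,\varphi)$, at a point $u$. It is cut out in $U$ by the equations $u_h\varphi=\varphi h$. A tangent vector is therefore an element $\xi\in K^1(M,M)$ with $d^1\xi=0$ and $\xi_h\varphi=0$ for all $h$. The last condition says that $\xi$, extended to $M[z^{-1}]$, maps $M'_u$ into $M_u$. So $\xi$ is a $1$-cocycle of $K(M'_u,M_u)$.

Every subobject of $M^+_u/M'_u$ has $\vartheta\le0$. By (4) and Lemma 3.1,
$$H^2K(M'_u,M_u)^*=\operatorname{Hom}(M_u,M^+_u/M'_u)=0.$$
Using (2), the space of $1$-cocycles has dimension
$$(\kappa_1-\kappa_2)(a+w,a)=(\kappa_1-\kappa_2)(a,a)-\ell.$$
Consequently the closure $\mathcal S_0$ of the image of $\mathcal Z_0$ is an irreducible projective variety of dimension at least $\ell$.

*Step 4: the top Chern class.* Choose $(u,p)\in\mathcal Z_0$. The section $\sigma_u$ of a bundle of rank $\ell$ has exactly one zero on $\mathcal S_0$. Hence $\dim\mathcal S_0=\ell$, and
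$$\deg\big(c_\ell(\mathcal V_u)\cap[\mathcal S_0]\big)>0$$
by [Fu, Props. 7.1 and 14.1], which do not require smoothness. The same number is obtained from $\mathcal V_y$ for any $y\in U'$. So $\sigma_y$ has a zero, and $y$ has a flag of type $a+w$. ∎

**Theorem 4.2.** *For every word, the following hold.*

1. *If $f=\sum\lambda_Z\rho_Z$ is homogeneous, then $\operatorname{Newt}(f)$ is the convex hull of the polytopes $\operatorname{Pol}(Z)$ with $\lambda_Z\ne0$.*
2. *We have $b_Z=\rho_Z+\sum_{Z'\ne Z}\lambda_{ZZ'}\rho_{Z'}$, where $\lambda_{ZZ'}\ne0$ implies $\operatorname{Pol}(Z')\subset\operatorname{Pol}(Z)$.*
3. *We have $\operatorname{Newt}(b_Z)=\operatorname{Pol}(Z)$, and the vertex coefficients of $\Psi(b_Z)$ are $1$.*

*Proof.* A vertex of the convex hull in (1) is the unique maximizer of some rational form. By Theorem 4.1, it belongs to exactly one of the polytopes involved, say $\operatorname{Pol}(Z)$. Its coefficient in $\Psi(f)$ is therefore $\lambda_Z$. This proves (1).

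Write $b_Z=\sum\lambda_{ZZ'}\rho_{Z'}$. By (F3), $\operatorname{Newt}(b_Z)\subset\operatorname{Pol}(Z)$, so (1) gives the inclusions in (2).

For a long word, inclusion of polytopes is a partial order on components, by Lemma 3.2. The invertible matrix $(\lambda_{ZZ'})$ is triangular for this order, so $\lambda_{ZZ}\ne0$. By the proof of (1), $\lambda_{ZZ}$ is a vertex coefficient of $\Psi(b_Z)$, hence a positive integer. The inverse matrix is integral by (F1) and (F2). Thus $\lambda_{ZZ}=1$.

This proves (2). Part (3) follows from (2) and the proof of (1). ∎

## 5. Reading rigidity from the polytope

Let $x,y$ be modules that have flags, with dimension vectors $\nu,\nu'$. Let $M^\pm$ and $N^\pm$ be their extreme flags, of types $a^\pm$ and $c^\pm$. Put $X=M^+/M^-$ and $Y=N^+/N^-$.

By Lemma 3.1, $H^2K(M^+,-)=0$. So the functor
$$E(x,-)=H^1K(M^+,-)$$
is right exact. Every map from $M^+$ to an object of $\mathcal J$ kills $M^-$. Hence
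$$\hom(X,N)-\dim E(x,N)=\kappa(a^+,[N])\qquad(N\in\mathcal J).\tag{6}$$
Define
$$\eta(x,y)=\kappa(a^+,c^-)+\hom(X,Y)=\kappa(a^+,c^+)+\dim E(x,Y).$$
By (1),
$$\eta(x,y)+\eta(y,x)\ge(\nu,\nu').\tag{7}$$
Call $x$ **$\mathbf i$-rigid** if $E(x,X)=0$. Equivalently, $\eta(x,x)=(\nu,\nu)/2$.

**Lemma 5.1.** *For a long word, $\operatorname{Hom}(X,Y)=\operatorname{Hom}_\Pi(x,y)$ and $\eta(x,y)=\hom(x,y)$. In particular, $x$ is $\mathbf i$-rigid if and only if its orbit is open.*

*Proof.* The module $M^+$ is generated in degrees at most $r/2$, where $N^-$ vanishes. So $K(M^+,N^-)=0$. This gives $\kappa(a^+,c^-)=0$ and
$$\operatorname{Hom}(X,Y)=H^0K(M^+,Y)=\operatorname{Hom}(M^+,N^+)=\operatorname{Hom}_\Pi(x,y).$$
The last assertion follows from (F4). ∎

We return to an arbitrary word.

**Lemma 5.2.** *Let $x$ be $\mathbf i$-rigid.*

1. *The point $a^+$ is the unique maximizer of $\kappa(a^+,\cdot)$ on $\operatorname{Pol}(x)$.*
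2. *We have $\displaystyle\eta(x,y)=\max_{c\in F(y)}\kappa(a^+,c)$ and $\displaystyle\eta(y,x)=\max_{c\in F(y)}\kappa(c,a^-)$.*
3. *If $\emptyset\ne\operatorname{Pol}(y)\subset\operatorname{Pol}(x)$, then $c^+=a^+$.*

*Proof.* By right exactness, $E(x,-)$ vanishes on quotients of direct sums of copies of $X$. For a nonzero quotient $N$ of $X$, equation (6) gives $\kappa(a^+,[N])=\hom(X,N)>0$. This is (1).

Let a flag of type $c$ in $y$ correspond to $Y'\subset Y$. By (6),
$$\kappa(a^+,c)\le\kappa(a^+,c^-)+\hom(X,Y')\le\eta(x,y).\tag{8}$$
Both inequalities are equalities when $Y'$ is the sum of the images of all maps $X\to Y$. This proves the first formula in (2).

Passing to dual modules and the reversed word reverses types, exchanges largest and smallest flags, and dualizes $X$ and $Y$. It also transposes $\kappa$. The first expression for $\eta$ then shows that $\eta(y^*,x^*)=\eta(x,y)$. So $x^*$ is rigid for the reversed word, and the second formula follows from the first.

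In (3), we have $\nu'=\nu$, and (2) gives $\eta(y,x)\le\eta(x,x)=(\nu,\nu)/2$. By (7), $\eta(x,y)\ge(\nu,\nu)/2=\kappa(a^+,a^+)$. Parts (1) and (2) now force $a^+\in F(y)$. This point maximizes $|\cdot|$ on $\operatorname{Pol}(x)$, so it equals $c^+$. ∎

We next prove a converse to Lemma 5.2(1) for general points. For a map $p:P_1\to P_0$ of projective $J$-modules, put
$$E(p,N)=\operatorname{coker}\big(\operatorname{Hom}(P_0,N)\to\operatorname{Hom}(P_1,N)\big).$$
The space $E(p,\operatorname{coker}p)$ is the normal space to the orbit of $p$ under $\operatorname{Aut}P_1\times\operatorname{Aut}P_0$. Call $p$ *rigid* if it vanishes. The rigid maps, if there are any, form one open orbit.

The following lemma is a form of a result of Asai [As, Thm. 3.1]. We give a direct proof, using a dimension count from [CB1].

**Lemma 5.3.** *Put $\delta(N)=\hom(P_0,N)-\hom(P_1,N)$. Suppose $\delta>0$ on every nonzero quotient of $C=\operatorname{coker}p$. Then a general map $P_1\to P_0$ is rigid.*

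*Proof.* Let $H_m=\operatorname{Hom}(P_1^m,P_0^m)$. Consider pairs $(q,f)$ with $q\in H_m$, $f:P_0^m\to C$ and $fq=0$.

If $f$ has image $C'$, the equation imposes $m\hom(P_1,C')$ independent linear conditions on $q$. So the pairs for which $C'$ has dimension vector $v$ form a set of dimension at most
$$\dim H_m+m\,\delta(v)+\dim\operatorname{Gr}_v(C).$$
Proper submodules of $C$ have $\delta(v)<\delta(C)$. For large $m$, all these dimensions are therefore at most $\dim H_m+m\delta(C)$. A general $q_m\in H_m$ then satisfies $\hom(\operatorname{coker}q_m,C)\le m\delta(C)$, which means $E(q_m,C)=0$.

Positivity of $\delta$ on all nonzero quotients of $\operatorname{coker}q$ is an open condition on $q$, since Grassmannians are projective. It holds for $p^{\oplus m}$, so it holds for $q_m$. Each nonzero quotient $N$ of $\operatorname{coker}q_m$ thus has $\hom(C,N)\ge\delta(N)>0$. It follows that $\operatorname{coker}q_m$ is filtered by quotients of $C$. As $E(q_m,-)$ is right exact, $q_m$ is rigid.

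The maps $q_m^{\oplus(m+1)}$ and $q_{m+1}^{\oplus m}$ are rigid elements of the same space, so they are isomorphic. By the Krull–Schmidt theorem, $q_m\cong q^{\oplus m}$ for some $q:P_1\to P_0$. This $q$ is rigid. ∎

**Proposition 5.4.** *Suppose $a=a^+(Z)$ is the unique maximizer of $\kappa(a,\cdot)$ on $\operatorname{Pol}(Z)$. Then $Z^\circ$ contains an $\mathbf i$-rigid module.*

*Proof.* Put $U=Z^\circ\cap\mathcal N_a$. For $u\in U$, the flag $M_u$ is the largest one, so $H^2K(M_u,-)=0$. Thus $U$ is smooth, and its tangent space at $u$ is the space $Z^1K(M_u,M_u)$ of $1$-cocycles.

The exact functors $K^j(M,-)$ on $\mathcal J$ are represented by projective $J$-modules $P_j$. The differentials give a complex
$$P_2\longrightarrow P_1\xrightarrow{\ p_u\ }P_0$$
depending algebraically on $u$. The first map is split injective, because $H^2=0$.

Fix $x\in U$ and a complement $P'_1$ to the image of $P_2$ at $x$. It remains a complement on an open neighbourhood $U_0$ of $x$. For $u\in U_0$, put $q_u=p_u|_{P'_1}$. Then $E(u,-)=E(q_u,-)$ and $\operatorname{coker}q_u=M_u^+/M_u^-$. So $u$ is $\mathbf i$-rigid exactly when $q_u$ is rigid.

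For $q_x$ we have $\delta=\kappa(a,\cdot)$, which is positive on nonzero quotients of $X$ by hypothesis. By Lemma 5.3, it suffices to show that
$$\operatorname{Aut}P'_1\times U_0\to\operatorname{Hom}(P'_1,P_0),\qquad(g,u)\mapsto q_ug$$
has surjective differential at $(1,x)$.

Let $\pi:P_0\to X$ be the cokernel map. As an element of $K^0(M,X)$, it is the projection $M_x\to X$. The directions in $\operatorname{Aut}P'_1$ give exactly the maps killed by $\pi$.

Keep $X$ and $\pi$ fixed. In $K^1(M,X)$ we have $\pi p_u=(h\pi-\pi u_h)_h$, whose derivative in the direction $\xi$ is $-\pi\xi$. The map
$$Z^1K(M_x,M_x)\to Z^1K(M_x,X)\cong\operatorname{Hom}(P'_1,X),\qquad\xi\mapsto\pi\xi$$
is onto, because $H^2K(M_x,M_x^-)=0$. Hence the differential is surjective. ∎

## 6. R-matrices and the proof of Theorem A

For an $R(\nu)$-module $L$, let $L_\zeta=\mathbb C[\zeta]\otimes L$, where $\deg\zeta=2$ and each polynomial generator $\mathsf x_p$ acts as $\mathsf x_p+\zeta$. By [KKK, §1.3], there is a homogeneous $\mathbb C[\zeta]$-linear intertwiner
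$$L_\zeta\circ L'\longrightarrow L'\circ L_\zeta$$
that is invertible over $\mathbb C(\zeta)$. After dividing it by the largest possible power of $\zeta$, its degree is by definition $\Lambda(L,L')$.

We also use the Mackey filtration [KL, §2.6]. We have $L\circ L'=\bigoplus_w\tau_w(L\otimes L')$, where $w$ runs over shuffles. In $1_b(L\circ L')$, group the shuffles according to the number $a_k$ of letters that the first factor contributes to the $k$-th block. This gives pieces $G(a,c)$ with $a+c=b$, built from $1_aL\otimes1_cL'$. They have three properties.

**(M1)** The sums of the pieces with $|a|\ge m$ are stable under the $\mathsf x_p$. Indeed, $\mathsf x_p\tau_w-\tau_w\mathsf x_{w^{-1}(p)}$ involves only shuffles below $w$ in the Bruhat order, and these put the first factor further left.

**(M2)** On the associated graded of $1_b(L_\zeta\circ L')$, the sum of the $\mathsf x_p$ over the $k$-th block acts on $G(a,c)[\zeta]$ as $a_k\zeta$ plus a nilpotent operator. The same eigenvalues occur on the corresponding piece $G'(c,a)[\zeta]$ of $1_b(L'\circ L_\zeta)$.

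**(M3)** We have $q^{\kappa(a,c)}\dim_qG(a,c)=q^{\kappa(c,a)}\dim_qG'(c,a)$. Indeed, crossings between different blocks contribute degree $-\sum_{k>l}(\alpha_{i_k},\alpha_{i_l})a_kc_l=-\kappa(a,c)+\sum a_kc_k$. Shuffles inside the blocks contribute symmetrically.

Let $e$ be the sum of the distinct idempotents $1_b$ of weight $\nu+\nu'$.

**Lemma 6.1.** *Let $L=L_Z$ and $L'=L_{Z'}$, with $1_aL\ne0$ and $1_cL'\ne0$. Assume that $a=a^+(Z)$ or $c=a^-(Z')$. Let*
$$\Theta:e(L_\zeta\circ L')\to e(L'\circ L_\zeta)$$
*be linear over $\mathbb C[\zeta]\otimes eR(\nu+\nu')e$, homogeneous of degree $D$, and invertible over $\mathbb C(\zeta)$. Then*
$$D\ge\kappa(a,c)-\kappa(c,a).$$
*If equality holds, the component $G(a,c)\to G'(c,a)$ of $\Theta|_{\zeta=0}$ is bijective.*

*Proof.* By (F3), every other nonzero piece $G(a',c')$ with $a'+c'=a+c$ has $|a'|<|a|$ and $|c'|>|c|$. By (M1), $G(a,c)$ is the first step of its filtration and $G'(c,a)$ is the last quotient of its filtration. Let
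$$\gamma:G(a,c)[\zeta]\to G'(c,a)[\zeta]$$
be the map induced by $\Theta$.

Over $\mathbb C(\zeta)$, property (M2) identifies both sides with the joint generalized eigenspaces of the block sums for the eigenvalues $(a_k\zeta)_k$. The map $\Theta$ commutes with these operators, so $\det\gamma\ne0$.

By (M3), $\det\gamma$ is a homogeneous element of $\mathbb C[\zeta]$ of degree
$$\big(D-\kappa(a,c)+\kappa(c,a)\big)\dim G(a,c).$$
This degree is nonnegative. If it is zero, $\gamma$ is invertible at $\zeta=0$. ∎

**Theorem 6.2.** *Let $\mathbf i$ be any word with $F(Z)\ne\emptyset$, and put $a=a^+(Z)$ and $L=L_Z$. The following are equivalent.*

* *(a) Exactly one composition factor of $L\circ L$, counted with multiplicity, has nonzero image under $\Psi$.*
* *(b) $\kappa(a,c)<\kappa(a,a)$ whenever $c\ne a$ and $1_cL\ne0$.*
* *(c) $Z^\circ$ contains an $\mathbf i$-rigid module.*

*These conditions imply $\Psi(b_Z)=\Psi(\rho_Z)$.*

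*Proof.* (a)⇒(b). By (a), $e(L\circ L)$ is a simple $eR(2\nu)e$-module. Restrict the intertwiner to $e(L_\zeta\circ L)$ and divide by the largest possible power of $\zeta$. The resulting map $\Theta$ specializes at $\zeta=0$ to a nonzero endomorphism of this simple module. That endomorphism is a scalar, so $D=0$.

By Theorem 4.2, $1_aL\ne0$. For $c\ne a$, a scalar has zero component from $G(a,c)$ to the different piece $G(c,a)$. Lemma 6.1 therefore gives $\kappa(a,c)<\kappa(c,a)$. By (1), these two numbers add up to $2\kappa(a,a)$. This proves (b).

(b)⇒(c). By Theorem 4.2(3), $a$ is the unique maximizer of $\kappa(a,\cdot)$ on $\operatorname{Pol}(Z)$. Apply Proposition 5.4.

(c)⇒(a). Let $x\in Z^\circ$ be $\mathbf i$-rigid. Then $x\oplus x$ is $\mathbf i$-rigid, with $a^+(x\oplus x)=2a$. Let $L_{Z'}$ be a composition factor of $L\circ L$ with $\Psi(b_{Z'})\ne0$. By positivity of characters and Theorem 4.2,
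$$\emptyset\ne\operatorname{Pol}(Z')\subset2\operatorname{Pol}(Z)\subset\operatorname{Pol}(x\oplus x).$$
Lemma 5.2(3) gives $a^+(Z')=2a$, so $t^{2a}$ occurs in $\Psi(b_{Z'})$. Its coefficient in $\Psi(b_Z)^2$ is $1$. This proves (a).

Finally, assume (c), and let $\rho_{Z'}$ occur in $b_Z$ with $\Psi(\rho_{Z'})\ne0$. Then $\emptyset\ne\operatorname{Pol}(Z')\subset\operatorname{Pol}(Z)$. Lemma 5.2(3) and Lemma 3.2 give $Z'=Z$. Hence $\Psi(b_Z)=\Psi(\rho_Z)$. ∎

**Proof of Theorem A.** Take a word that is long for the weight $2\nu$. Since $\Psi$ is injective, (a) says that $L_Z$ is real. By Lemma 5.1, (c) says that $Z$ is rigid. Injectivity also turns the last assertion into $b_Z=\rho_Z$. ∎

In particular, condition (b) for a long word tests reality using only the support of the character of $L$.

## 7. Proof of Theorem B

Put $\mathfrak d(L,L')=\frac12\big(\Lambda(L,L')+\Lambda(L',L)\big)$. For $L$ real and $L'$ simple, we use these facts from [KKKO1, Thm. 3.2] and [KKKO2, §3.2 and Thm. 4.1.1].

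* $\mathfrak d(L,L')$ is a nonnegative integer. It vanishes exactly when $L\circ L'$ is simple.
* $L\circ L'$ has a simple head $H$ and a simple socle $H'$, each occurring once as a composition factor.
* Every composition factor $S$ satisfies $\Lambda(L,S)\le\Lambda(L,L')$, with equality exactly for $H$. It also satisfies $\Lambda(S,L)\le\Lambda(L',L)$, with equality exactly for $H'$.

If $\mathfrak d(L,L')>0$, then $H\not\cong H'$. So $\mathfrak d(L,H)$ and $\mathfrak d(L,H')$ are both smaller than $\mathfrak d(L,L')$. A similar descent is used in [LM4, Dr].

Let $L=L_Z$ be real. By Theorem A, $Z^\circ$ contains a module $x$ with $\operatorname{Ext}^1(x,x)=0$. For a long word, Lemmas 5.1 and 5.2 and Theorem 4.2 give
$$\hom(Z,Z')=\max_{1_cL_{Z'}\ne0}\kappa(a^+,c),\qquad\hom(Z',Z)=\max_{1_cL_{Z'}\ne0}\kappa(c,a^-),\tag{9}$$
where $a^\pm=a^\pm(Z)$.

**Degrees.** For $L'=L_{Z'}$, define
$$\Delta(L')=\Lambda(L,L')+(\nu,\nu')-2\hom(Z,Z'),$$
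$$\Delta'(L')=\Lambda(L',L)+(\nu,\nu')-2\hom(Z',Z).$$
Both are nonnegative, by Lemma 6.1, (1) and (9). By (F4),
$$\Delta(L')+\Delta'(L')=2\mathfrak d(L,L')-2\operatorname{ext}^1(Z,Z').\tag{10}$$
We show that both vanish, by induction on $\mathfrak d(L,L')$. If $\mathfrak d(L,L')=0$, this follows from (10).

Otherwise write $H=L_{Z''}$. Since $\operatorname{Pol}(Z'')\subset\operatorname{Pol}(Z)+\operatorname{Pol}(Z')$, formula (9) gives
$$\hom(Z,Z'')\le(\nu,\nu)/2+\hom(Z,Z').$$
Together with $\Lambda(L,H)=\Lambda(L,L')$, this yields $\Delta(L')\le\Delta(H)$, and $\Delta(H)=0$ by induction. In the same way, $\Delta'(L')\le\Delta'(H')=0$.

This proves the degree formulas. By (10), $\mathfrak d(L,L')=\operatorname{ext}^1(Z,Z')$, which gives the simplicity criterion.

**The head.** Let $y\in Z'^\circ$, and let $c$ be the type of the flag
$$N'=N^-+\sum_{\varphi\in\operatorname{Hom}(x,y)}\varphi(M^+).$$
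By (8) and Lemma 5.1, $N'$ is the smallest flag in $y$ maximizing $\kappa(a^+,\cdot)$. For small $\epsilon>0$, the form $\theta=\kappa(a^+,\cdot)-\epsilon|\cdot|$ therefore has the unique maximizer $a^++c$ on $\operatorname{Pol}(Z)+\operatorname{Pol}(Z')$.

The monomial $t^{a^++c}$ occurs in $\Psi(b_Z)\Psi(b_{Z'})$. It thus occurs in $\Psi(b_{Z''})$ for some composition factor $L_{Z''}$ of $L\circ L'$. By (9),
$$\hom(Z,Z'')=(\nu,\nu)/2+\hom(Z,Z').$$
The degree formula gives $\Lambda(L,L_{Z''})=\Lambda(L,L')$. So $L_{Z''}$ is the head.

Now let $0\to x\to u\to y\to0$ be a general point of $Z'*Z$. A flag in $u$ induces flags in $x$ and $y$, so $\operatorname{Pol}(u)\subset\operatorname{Pol}(Z)+\operatorname{Pol}(Z')$.

Add to the smallest flag of $u$ all the images $\psi(M^+)$, for $\psi\in\operatorname{Hom}(x,u)$. The resulting flag meets $x$ in $M^+$. Its image in $y$ is $N'$, because $\operatorname{Ext}^1(x,x)=0$ allows every map $x\to y$ to be lifted. So its type is $a^++c$.

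Thus $a^++c$ is the unique maximizer of $\theta$ on both $\operatorname{Pol}(Z'')$ and $\operatorname{Pol}(Z'*Z)$. Theorem 4.1 gives $Z''=Z'*Z$. ∎

## 8. Proof of Theorem D

After a shift, assume all segments lie in $I=\{1,\dots,d\}$, with $d\ge2$. Use the graph $A_d$ and the word
$$\mathbf i=(d,d-1,\dots,1)^n.$$
Write $t_{k,i}$ for the variable attached to the letter $i$ in the $k$-th copy.

A $\Pi$-module is a graded space with commuting operators $A,B$ of degrees $-1,+1$. A flag is the same as a chain of submodules
$$0=x^{(0)}\subset\dots\subset x^{(n)}=x\quad\text{with}\quad Ax^{(k)}\subset x^{(k-1)}.\tag{11}$$
If $A^n=0$, the largest flag is $(\ker A^k)_k$ and the smallest is $(\operatorname{im}A^{n-k})_k$. Let $Z_{\mathfrak m}$ be the closure of the locus where $A$ has graded Jordan type $\mathfrak m$. It is a component.

### Passage to the Yangian

Identify quiver Hecke modules of type A with modules over degenerate affine Hecke algebras [BK, Ro]. Let $\mathcal D$ be the skew Drinfeld functor of [KN, §1]. It is exact, is multiplicative on Grothendieck rings, and sends simple modules to simple modules or zero [Ar].

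The functor $\mathcal D$ sends the one-dimensional module with weight $(p,p+1,\dots,q)$ to $A_p^{q-p+1}$. The Gelfand–Tsetlin character of the latter is
$$\sum_{1\le k_p<\dots<k_q\le n}t_{k_p,p}\cdots t_{k_q,q}.$$
This is also the image of the one-dimensional module under $\Psi$. These modules generate the Grothendieck ring, and Gelfand–Tsetlin characters are multiplicative [Kn]. Hence $\Psi([L])$ is the character of $\mathcal D(L)$ for every $L$.

By Theorem 4.2 and (F3), the highest monomial of $\mathcal D(L_{Z_{\mathfrak m}})$ is given by the flag $(\ker A^k)_k$. It is the product of the highest monomials of the segments. Thus $\mathcal D(L_{Z_{\mathfrak m}})=V(\mathfrak m)$.

Condition (a) of Theorem 6.2 now says precisely that $V(\mathfrak m)\otimes V(\mathfrak m)$ is irreducible. It remains to make condition (c) explicit.

### Computing $E(x,X)$

Let $x=(W,A,B)$, and let $N$ be $M^+$ or $M^-$, viewed as a chain (11). Let $F^s_j$ be the space of degree $j$ linear maps $W\to W$ that send $\ker A^k$ into $N^{(k-s)}$ for $1\le k\le n$. Up to signs, $K(M^+,N)$ is the complex
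$$F_0^0\xrightarrow{(\operatorname{ad}A,\ \operatorname{ad}B)}F^1_{-1}\oplus F^0_1\xrightarrow{(-\operatorname{ad}B,\ \operatorname{ad}A)}F^1_0 .$$

The map $\operatorname{ad}A:F^0_j\to F^1_{j-1}$ is onto. To see this, take a Jordan block with basis $v_1,\dots,v_l$ and $Av_k=v_{k-1}$. Given $\psi$, set $\varphi(v_l)=0$ and define recursively $\varphi(v_{k-1})=A\varphi(v_k)-\psi(v_k)$. The equation for $k=1$ holds because $N^{(0)}=0$.

The kernel of $\operatorname{ad}A$ consists of the $A$-linear maps that send the generator of each block of length $l$ into $N^{(l)}$. For $N=M^+$, these are all the $A$-linear maps. For $N=M^-$, we have $N^{(l)}=\operatorname{im}A^{n-l}$, so they are the maps factoring through a free $\mathbb C[A]/(A^n)$-module.

Therefore $K(M^+,X)$ is quasi-isomorphic to $\operatorname{ad}B:\mathcal E_0\to\mathcal E_1$, and
$$E(x,X)=\mathcal E_1/[B,\mathcal E_0].$$
Vanishing of this space is an open condition on $B$. A general $B$ gives a point of $Z_{\mathfrak m}^\circ$. Conversely, every point of $Z^\circ_{\mathfrak m}$ has Jordan type $\mathfrak m$, since $a^+$ determines that type. Theorem D now follows from Theorem 6.2. ∎

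The last assertion of Theorem 6.2 gives a character formula.

**Corollary 8.1.** *If $V(\mathfrak m)$ is real, its Gelfand–Tsetlin character is $\sum_a\chi(\mathrm{Fl}_a)\,t^a$. Here $\mathrm{Fl}_a$ is the variety of chains (11) of type $a$ in $(W,A,B)$, for a general $B$ of degree $1$ commuting with $A$.*

**Example.** Take Leclerc's multisegment $\mathfrak m=[1,2]+[2,4]+[3,3]+[4,5]$. For $n\ge4$, the space $\mathcal E_1$ has dimension $4$, while $[B,\mathcal E_0]$ has dimension at most $3$. So $V(\mathfrak m)$ is not real. For $n=3$, the block $[2,4]$ is free, $\dim\mathcal E_1=2$, and $\operatorname{ad}B$ is onto for general $B$. So $V(\mathfrak m)$ is real.
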